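\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=1.1in,right=1.1in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title[The complex Hessian Sobolev inequality]{The critical Sobolev inequality for complex Hessian operators: best constant and extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find a divergence identity of Obata and Jerison--Lee type for the complex $k$-Hessian operator on $\C^n$, $2\le k<n$. With a variational construction on large balls, it gives the Sobolev inequality for $k$-subharmonic functions at the critical exponent $n(k+1)/(n-k)$, with the best constant and without any symmetry assumption. We also classify the extremal functions and the finite energy solutions of the critical equation, and we obtain the endpoint case of the volume--capacity inequality of Dinew and Ko\l odziej.
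\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the endpoint case of the Sobolev inequality for the complex $k$-Hessian operator. Let $2\le k<n$. For a real $C^2$ function $u$ on an open subset of $\C^n$, let $\sigma_k[u]$ be the $k$-th elementary symmetric function of the eigenvalues of $(u_{i\bar j})$. We call $u$ \emph{admissible} if these eigenvalues lie in $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$, and \emph{$k$-subharmonic} if they lie in $\overline{\Gamma_k}$. A continuous function is $k$-subharmonic if its mollifications are, and then $\sigma_k[u]$ is a positive measure \cite{Blo05}.

For an open set $\Omega\subset\C^n$, let $\D(\Omega)$ be the class of continuous negative $k$-subharmonic functions $u$ on $\Omega$ such that $\{u\le -t\}$ is compact for every $t>0$. In other words, $u$ tends to zero at $\partial\Omega$ and at infinity. We put
\[
E(u)=\int_\Omega |u|\,\sigma_k[u],\qquad m=\frac{n-k}{k},\qquad p=\frac{k(n+1)}{n-k},\qquad q=p+1=\frac{n(k+1)}{n-k}.
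\]

\begin{theorem}[\cite{AC20}]\label{thm:known}
Let $\Omega$ be a bounded domain and $1\le r<q$. There is a constant $C=C(n,k,r,\Omega)$ such that
\begin{equation}\label{eq:sub}
\|u\|_{L^r(\Omega)}^{k+1}\le C\,E(u)\qquad\text{for all }u\in\D(\Omega).
\end{equation}
\end{theorem}

For $r=q$ the inequality is invariant under dilations, and its Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\sigma_k[u]=(-u)^p\ \text{ in }\C^n,\qquad u\in\D(\C^n),\qquad E(u)<\infty.
\end{equation}

When $k=1$, the best constant is due to Aubin \cite{Aub76} and Talenti \cite{Tal76}, and the solutions were classified by Caffarelli--Gidas--Spruck \cite{CGS89}.

For the real $k$-Hessian operator, X.-J. Wang \cite{Wan94} proved the critical inequality with its best constant. Dai--Fu--Gui--Qin \cite{DFGQ26} recently obtained optimal rigidity results for the corresponding Lane--Emden equation.

When $k=n$, the Sobolev inequality is replaced by the Moser--Trudinger inequality studied by Berman--Berndtsson \cite{BB22}. Their conjecture on the radial symmetry of solutions of the mean field equation on the ball was proved very recently by Chen--Ma \cite{CM26} and Deng--Wang--Zhou \cite{DWZ26}.

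For $2\le k<n$ the usual reductions to radial functions are not available. A reflection in a real hyperplane does not preserve $\sigma_k[u]$, and Schwarz symmetrization need not preserve $k$-subharmonicity. Theorem \ref{thm:known} rests instead on the estimate
\begin{equation}\label{eq:DK}
|A|\le C\operatorname{Cap}_k(A,\Omega)^{\tau},\qquad \tau<\frac n{n-k},
\end{equation}
of Dinew--Ko\l odziej \cite{DK14}; see also Wang--Zhou \cite{WZ24}. Here $\operatorname{Cap}_k(A,\Omega)$ is the supremum of $\int_A\sigma_k[\phi]$ over $k$-subharmonic $\phi$ on $\Omega$ with $-1\le\phi\le0$. Both estimates stop short of the critical exponent. To our knowledge, even the first of the following questions has been open.

\begin{problem}
Does \eqref{eq:sub} hold for $r=q$? If so, what are the best constant and the extremal functions?
\end{problem}

The natural candidates are the functions $U_s(z)=(s+|z|^2)^{-m}$, $s>0$. A direct computation gives
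\begin{equation}\label{eq:bubble}
\sigma_k[-U_s]=D\,s\,U_s^p,\qquad E(-U_s)=S\,\|U_s\|_{L^q}^{k+1},
\end{equation}
where
\[
D=\binom nk m^k,\qquad S=\binom nk\left(\frac{\pi(n-k)}{k}\right)^k\left(\frac{\Gamma(n/k)}{\Gamma(n+n/k)}\right)^{k/n}.
\]
We show that they are optimal.

\begin{theorem}\label{thm:main}
Let $2\le k<n$. For every open set $\Omega\subset\C^n$ and every $u\in\D(\Omega)$,
\begin{equation}\label{eq:main}
S\,\|u\|_{L^q(\Omega)}^{k+1}\le E(u).
\end{equation}
If $\Omega=\C^n$ and $E(u)<\infty$, equality holds if and only if
\begin{equation}\label{eq:family}
u(z)=-\big(s+b|z-z_0|^2\big)^{-\frac{n-k}{k}}\qquad\text{for some }s,b>0,\ z_0\in\C^n.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:class}
Every solution of \eqref{eq:EL} in the sense of measures has the form \eqref{eq:family}, with $Dsb^k=1$.
\end{theorem}

\begin{corollary}\label{cor:cap}
For every bounded domain $\Omega$, the estimate \eqref{eq:DK} holds with $\tau=n/(n-k)$ and $C=C(n,k)$, for all Borel sets $A\subset\Omega$.
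\end{corollary}

The constant $S$ is also optimal on every ball, as one sees by testing with $U_s(R)-U_s$ on $B_R$ and letting $s\to0$. Solutions of infinite energy are not treated here.

Our method comes from Lin--Ma \cite{LM24}, who classified the cylindrically symmetric solutions of a Hardy--Sobolev--Maz'ya equation for the $p$-Laplacian. Following Obata \cite{Oba71}, Jerison--Lee \cite{JL88}, Garofalo--Vassilev \cite{GV01} and Serrin--Zou \cite{SZ02}, they build a vector field from a negative power of the solution. They then add a second field, which comes from differentiating the equation, so that the divergence becomes a sum of squares although the equation is not autonomous.

We do the same for $v=(c-u)^{-1/m}$, with the Pohozaev field as the second field. The resulting divergence is nonnegative whenever $\sigma_k[u]/(c-u)^p$ is an increasing function of $v-|z|^2$. This leaves enough freedom to truncate the critical nonlinearity, so we need neither concentration compactness nor interior regularity.

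In Section 2 we recall some known facts, prove a priori estimates, and use them to construct smooth maximizers of truncated functionals on balls. In Section 3 we derive the identity and prove the three results.

\section{Approximating solutions and a priori estimates}

We write $\kappa=n/(n-k)=1+1/m$ and $q'=q/p$. Repeated indices are summed, and $B_R$ is the ball of radius $R$ about the origin. For a smooth function $u$ we put $T^{i\bar j}=\partial\sigma_k/\partial u_{i\bar j}$. If $F=\sigma_k[u]$, then
\begin{equation}\label{eq:T}
\partial_iT^{i\bar j}=\partial_{\bar j}T^{i\bar j}=0,\qquad T^{i\bar j}u_{i\bar j}=kF,\qquad T^{i\bar j}u_{i\bar jl}=F_l.
\end{equation}
We start with three known results.

\begin{proposition}[see \cite{Wan09}]\label{prop:alg}
The cone $\Gamma_k$ is convex and $\sigma_k^{1/k}$ is concave on it. For $\lambda\in\Gamma_k$ and $T_i=\partial\sigma_k/\partial\lambda_i$, we have $|\lambda|\le\sigma_1$ and, with $c=c(n,k)>0$,
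\[
T_i\ge c\,\frac{\sigma_k}{\sigma_1},\qquad \prod_iT_i\ge c\,\sigma_k^{\frac{n(k-1)}k},\qquad \sum_iT_i\ge c\,\sigma_1^{\frac1{k-1}}\sigma_k^{\frac{k-2}{k-1}}.
\]
\end{proposition}

\begin{proposition}[\cite{Li04,CP22}]\label{prop:dir}
Let $\Omega$ be a smooth bounded open set which carries an admissible function in $C^\infty(\overline\Omega)$ vanishing on $\partial\Omega$. For every positive $F\in C^\infty(\overline\Omega)$ there is a unique admissible $\phi\in C^\infty(\overline\Omega)$ with $\sigma_k[\phi]=F$ in $\Omega$ and $\phi=0$ on $\partial\Omega$.
\end{proposition}

We denote this solution by $\PP_\Omega F$, or by $\PP_RF$ when $\Omega=B_R$.

\begin{proposition}[\cite{Blo05}]\label{prop:weak}
On continuous $k$-subharmonic functions, $\sigma_k[u]$ is weakly continuous under locally uniform convergence. If $\Omega$ is bounded, $u,\phi\in C(\overline\Omega)$ are $k$-subharmonic, $\sigma_k[\phi]\ge\sigma_k[u]$ in $\Omega$ and $\phi\le u$ on $\partial\Omega$, then $\phi\le u$ in $\Omega$.
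\end{proposition}

The first part of the next lemma is also standard, see \cite{Lu15}. We include the proof because we need the case of equality.

\begin{lemma}\label{lem:convex}
\textup{(i)} Let $\Omega$ be smooth and bounded. Then $E$ is convex on the $k$-subharmonic functions in $C^\infty(\overline\Omega)$ which vanish on $\partial\Omega$. If $u,\psi$ are two such functions and $\psi$ is admissible, then
\begin{equation}\label{eq:young}
(k+1)\int_\Omega|u|\,\sigma_k[\psi]\le E(u)+kE(\psi),
\end{equation}
with equality only if $u=\psi$.

\textup{(ii)} Let $\Omega$ be any open set, $u\in\D(\Omega)$, $t>0$ and $\{u\le-t\}\subset B_R$. For every positive $F\in C^\infty(\overline{B_R})$,
\begin{equation}\label{eq:holder}
\int_{\{u<-t\}}(|u|-t)F\le E(u)^{\frac1{k+1}}E(\PP_RF)^{\frac k{k+1}}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Let $d=u-\psi$ and $e(t)=E(\psi+td)$. Integration by parts and \eqref{eq:T} give
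\[
e'(t)=-(k+1)\int d\,\sigma_k[\psi+td],\qquad e''(t)=(k+1)\int T^{i\bar j}d_id_{\bar j}\ge0,
\]
where $T$ is evaluated at $\psi+td$. If $\psi$ is admissible, $T$ is positive definite for $0\le t<1$. Hence $e(1)\ge e(0)+e'(0)$, strictly unless $d=0$, and this is \eqref{eq:young}. Replacing $u$ by a multiple and optimizing, we also get
\begin{equation}\label{eq:holder0}
\int_\Omega|u|\,\sigma_k[\psi]\le E(u)^{\frac1{k+1}}E(\psi)^{\frac k{k+1}}.
\end{equation}

(ii) Choose an open set $\Omega'$ with $\{u\le-t\}\subset\Omega'\Subset\Omega\cap B_R$. Let $u_\varepsilon$ be the mollification of $u$ at scale $\varepsilon$ plus $\varepsilon|z|^2$, and let $-t_\varepsilon\to-t$ be regular values of $u_\varepsilon$. For small $\varepsilon$, the set $\Omega_\varepsilon=\{z\in\Omega':u_\varepsilon<-t_\varepsilon\}$ is relatively compact in $\Omega'$, and Proposition \ref{prop:dir} applies to it. The function $\psi=\PP_{\Omega_\varepsilon}F$ satisfies $\PP_RF\le\psi\le0$, so $E(\psi)\le E(\PP_RF)$. Apply \eqref{eq:holder0} on $\Omega_\varepsilon$ to $u_\varepsilon+t_\varepsilon$ and $\psi$. By Proposition \ref{prop:weak}, the energy of $u_\varepsilon+t_\varepsilon$ tends to $\int(|u|-t)_+\sigma_k[u]\le E(u)$.
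\end{proof}

Next we compute on a sphere.

\begin{lemma}\label{lem:bdry}
Let $u\in C^\infty(\overline{B_R})$ be constant on $\partial B_R$ and let $F=\sigma_k[u]$. On $\partial B_R$ write $u_i=f\bar z^i$, where $f=R^{-2}z^lu_l$ is real. At the point $(0,\dots,0,R)$ we have $u_{i\bar n}=Rf_i$ for $i<n$, and
\begin{gather}
F=\tbinom{n-1}{k}f^k+\tbinom{n-1}{k-1}f^{k-1}u_{n\bar n}-\tbinom{n-2}{k-2}f^{k-2}\textstyle\sum_{i<n}|u_{i\bar n}|^2,\label{eq:b1}\\
T^{n\bar n}=\tfrac kn\tbinom nkf^{k-1},\qquad T^{i\bar n}u_{i\bar n}=F-\tfrac1\kappa\tbinom nkf^k,\qquad \re\,(T^{i\bar n}u_{in})=F-\tbinom nkf^k.\label{eq:b2}
\end{gather}
\end{lemma}

\begin{proof}
At this point the vectors $\partial_i$ $(i<n)$ and $\partial_n-\partial_{\bar n}$ are tangent to the sphere. Applying them to $u_{\bar j}=fz^j$ and $u_n=f\bar z^n$, we get
\[
u_{i\bar j}=f\delta_{ij},\quad u_{i\bar n}=u_{in}=Rf_i\quad(i,j<n),\qquad \re u_{nn}=u_{n\bar n}-f.
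\]
Summing the principal $k\times k$ minors gives \eqref{eq:b1} and the value of $T^{n\bar n}$. The minors which involve the index $n$ are linear in the column $(u_{i\bar n})_i$, and this gives the second formula in \eqref{eq:b2}. The third follows from the first two.
\end{proof}

We now construct the approximating solutions. The map $\mathcal M$ below is an analogue of the Ricci iteration used by Guedj--Kolev--Yeganefar \cite{GKY13} when $k=n$. Our functional is not convex, so we maximize it over an invariant convex set instead of iterating.

\begin{proposition}\label{prop:var}
Let $H(z,t)$ be smooth on $\overline{B_R}\times(-\infty,0]$ and bounded between two positive constants. Put
\[
\Phi(\phi)=\int_{B_R}\int_{\phi(z)}^0H(z,t)\,dt\,dV(z).
\]
Let $u_0\in C^\infty(\overline{B_R})$ be admissible and vanish on $\partial B_R$. Then there are $\mu>0$ and an admissible $u\in C^\infty(\overline{B_R})$, vanishing on $\partial B_R$, such that
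\[
\sigma_k[u]=\mu H(z,u),\qquad E(u)=E(u_0),\qquad \Phi(u)\ge\Phi(u_0).
\]
\end{proposition}

\begin{proof}
Let $\phi\in C^\infty(\overline{B_R})$ be $k$-subharmonic and vanish on $\partial B_R$. Let $\psi=\mathcal M\phi$ be the positive multiple of $\PP_R(H(\cdot,\phi))$ with $E(\psi)=E(u_0)$. Thus
\[
\sigma_k[\psi]=F:=\mu H(\cdot,\phi)
\]
for some $\mu>0$. Put $\mathcal L=T^{i\bar j}\partial_i\partial_{\bar j}$, with $T$ evaluated at $\psi$. We shall choose successively constants $M_0,M_1,M_2,\alpha,N_2,N_3,\dots$ so that the bounds
\begin{equation}\label{eq:bounds}
\phi\ge M_0(|z|^2-R^2),\quad|\nabla\phi|\le M_1,\quad\sigma_1[\phi]\le M_2,\quad\|\phi\|_{C^{j,\alpha}}\le N_j\ \ (j\ge2)
\end{equation}
hold for $u_0$ and pass from $\phi$ to $\psi$. In each step, $c$ and $C$ depend only on the data and on the constants already chosen.

\emph{The $C^0$ estimate.} Comparison with multiples of $|z|^2-R^2$ gives $c\le\mu\le C$, $c\le F\le C$ and
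\[
c(R^2-|z|^2)\le-\psi\le C(R^2-|z|^2).
\]
So any large $M_0$ will do. The function $f$ attached to $\psi$ by Lemma \ref{lem:bdry} satisfies $c\le f\le C$.

\emph{The gradient estimate.} The first bound in \eqref{eq:bounds} controls the normal derivative of $\phi$. Hence $\int\Delta\phi\le C$ and $\int|\nabla\phi|^2=\int|\phi|\Delta\phi\le C$. For a real unit vector $e$ we have $\mathcal L(\partial_e\psi)=\partial_eF$, and $\det T\ge c$ by Proposition \ref{prop:alg}. The Alexandrov maximum principle \cite[Theorem 9.1]{GT} gives
\[
\|\nabla\psi\|_\infty\le C\big(1+\|\nabla\phi\|_{L^{2n}}\big)\le C\big(1+\|\nabla\phi\|_\infty^{1-1/n}\big).
\]
So any large $M_1$ will do.

\emph{The Laplacian estimate.} Let $X$ be a real vector field generated by the unitary group. Then $X\psi=0$ on $\partial B_R$, $|\mathcal L(X\psi)|=|XF|\le C$ and $\mathcal L\psi=kF\ge c$. Hence $|X\psi|\le C|\psi|$. Since $X$ commutes with the radial derivative, $|Xf|\le C$. These fields span the tangent spaces of the sphere, so \eqref{eq:b1} gives $\sigma_1[\psi]\le C$ on $\partial B_R$. In the interior, concavity gives
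\[
\mathcal L\sigma_1[\psi]\ge \tfrac k4F^{1-1/k}\Delta(F^{1/k})\ge-C\big(1+\sup\sigma_1[\phi]\big).
\]
Let $\Lambda=\sup\sigma_1[\psi]$. At a maximum point of $\sigma_1[\psi]+\Lambda|z|^2/(2R^2)$ we have $\sigma_1[\psi]\ge\Lambda/2$. If this point is on the boundary, then $\Lambda\le C$. If it is interior, then by Proposition \ref{prop:alg},
\[
C\big(1+\sup\sigma_1[\phi]\big)\ge c\Lambda\operatorname{tr}T\ge c\Lambda^{\frac k{k-1}}.
\]
In both cases $\Lambda\le C(1+\sup\sigma_1[\phi])^{1-1/k}$. So any large $M_2$ will do.

\emph{Higher derivatives.} Now $(\psi_{i\bar j})$ takes values in a fixed compact set of admissible matrices. By concavity and homogeneity, $\psi$ solves the Bellman equation $\inf_a a^{i\bar j}\psi_{i\bar j}=F^{1/k}$, where $a$ runs over the gradients of $\sigma_k^{1/k}$ on that set. This equation is concave and uniformly elliptic, and its right side is bounded in $C^1$. The interior and boundary $C^{2,\alpha}$ estimates \cite{CC95,SS14} determine $\alpha$ and $N_2$. Schauder estimates then determine $N_{j+1}$ from $N_j$.

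Let $\mathcal C$ be the set of those $\phi$ which satisfy \eqref{eq:bounds} and $E(\phi)\le E(u_0)$. It contains $u_0$, it is compact in $C^\infty(\overline{B_R})$, it is convex by Lemma \ref{lem:convex}, and $\mathcal M\mathcal C\subset\mathcal C$. Let $u$ maximize $\Phi$ on $\mathcal C$ and put $\psi=\mathcal Mu$. Then
\[
0\ge\frac d{dt}\Big|_{t=0}\Phi\big(u+t(\psi-u)\big)=\frac1\mu\Big(E(\psi)-\int|u|\,\sigma_k[\psi]\Big).
\]
Since $E(u)\le E(\psi)$, equality must hold in \eqref{eq:young}. Hence $u=\psi$.
\end{proof}

\section{Best constant and classification of finite energy solutions}

We first establish the identity and then apply it to solutions on large balls.

Let $u$ be smooth and admissible, and let $c$ be a constant with $w=c-u>0$. We put
\[
v=w^{-1/m},\qquad F=\sigma_k[u]=Kw^p,\qquad L^{l\bar j}=T^{i\bar j}u_{i\bar l}-\frac knF\delta_{lj}.
\]
By \eqref{eq:T}, $\partial_{\bar j}L^{l\bar j}=\kappa^{-1}F_{\bar l}$. At a point where $(u_{i\bar j})$ is diagonal with entries $\lambda_i$, the matrices $T$ and $L$ are diagonal with entries $T_i$ and $L_i=\lambda_iT_i-\frac kn\sigma_k$.

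We need a refinement of the Newton--Maclaurin inequality. It involves only eigenvalues, and inequalities of this kind belong to the real theory (compare \cite{Gon05,DFGQ26}), so we claim no novelty for it.

\begin{lemma}\label{lem:newton}
If $\lambda\in\Gamma_k$, then $\sum_j\lambda_jL_j\ge\kappa L_i^2/T_i$ for every $i$.
\end{lemma}

\begin{proof}
We may take $i=1$. Let $s_j=\sigma_j(\lambda_2,\dots,\lambda_n)$, so that $s_1,\dots,s_{k-1}>0$ and $\sigma_j=\lambda_1s_{j-1}+s_j$. We have
\[
T_1=s_{k-1},\qquad L_1=\frac{\lambda_1s_{k-1}}\kappa-\frac kns_k,\qquad\sum_j\lambda_jL_j=\frac{\sigma_1\sigma_k}\kappa-(k+1)\sigma_{k+1}.
\]
In the difference of the two sides the terms with $\lambda_1^2$ cancel. Substituting $\lambda_1=(\sigma_k-s_k)/s_{k-1}$, we get
\begin{align*}
\sum_j\lambda_jL_j-\kappa\frac{L_1^2}{T_1}={}&\frac{\sigma_k}{ns_{k-1}}\Big[(n-k)s_1s_{k-1}-k(n-1)s_k\Big]\\
&+\frac1{s_{k-1}}\Big[\frac{k(n-k-1)}{n-k}s_k^2-(k+1)s_{k-1}s_{k+1}\Big].
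\end{align*}
Let $e_j=s_j/\binom{n-1}j$. Newton's inequalities $e_{j-1}e_{j+1}\le e_j^2$ hold for all real vectors. The one with $j=k$ says that the second bracket is nonnegative; for $k=n-1$ this bracket is zero. Those with $j<k$ give $e_k/e_{k-1}\le e_1$, which says that the first bracket is nonnegative.
\end{proof}

Write $|\partial u|^2=u_lu_{\bar l}$ and $\theta=z^lu_l$. For $\beta\in\mathbb R$ we define the vector fields
\begin{align*}
Y^{\bar j}&=v\Big(T^{i\bar j}u_{il}u_{\bar l}+L^{l\bar j}u_l+(\kappa+1)\frac{|\partial u|^2}{w}T^{i\bar j}u_i\Big),\\
Z^{\bar j}&=wT^{i\bar j}\theta_i+\bar\theta\,T^{i\bar j}u_i-\frac knwF\bar z^j,\\
W&=Y-\kappa\gamma\beta Z,\qquad\text{where }\gamma=m(1+\kappa^{-1}).
\end{align*}
All our results depend on the following identity.

\begin{proposition}\label{prop:id}
There is a function $Q\ge0$ such that
\begin{equation}\label{eq:id}
\re\,\partial_{\bar j}W^{\bar j}=\frac{m^2w^2}{v}T^{i\bar j}v_{il}v_{\bar j\bar l}+vQ+\gamma w^q\re\big[K_l\,(v-\beta|z|^2)_{\bar l}\big].
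\end{equation}
\end{proposition}

\begin{proof}
We have
\[
v_l=(\kappa-1)\frac vwu_l,\qquad\Big(\frac vw\Big)_l=\kappa\frac v{w^2}u_l,\qquad v_{il}=\frac v{mw}\Big(u_{il}+\kappa\frac{u_iu_l}w\Big).
\]
Put $a=T^{i\bar j}u_{il}u_{\bar j}u_{\bar l}$, $\ell=L^{l\bar j}u_lu_{\bar j}$ and $\tau=T^{i\bar j}u_iu_{\bar j}$. By \eqref{eq:T},
\begin{align*}
\partial_{\bar j}\big(vT^{i\bar j}u_{il}u_{\bar l}\big)&=v\Big(T^{i\bar j}u_{il}u_{\bar j\bar l}+F_lu_{\bar l}+(\kappa-1)\frac aw\Big),\\
\partial_{\bar j}\big(vL^{l\bar j}u_l\big)&=v\Big(\sum_i\lambda_iL_i+\frac1\kappa F_{\bar l}u_l+(\kappa-1)\frac\ell w\Big),\\
\partial_{\bar j}\Big(\frac vw|\partial u|^2T^{i\bar j}u_i\Big)&=\frac vw\Big(\frac{k(n+1)}nF|\partial u|^2+\ell+\bar a+\kappa\frac{|\partial u|^2\tau}w\Big).
\end{align*}
We add the first two lines and $\kappa+1$ times the third, and take real parts. Since $k(n+1)/n=p/\kappa$, the terms containing $F$ add up to
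\[
(1+\kappa^{-1})\,v\Big(\re F_lu_{\bar l}+p\frac Fw|\partial u|^2\Big)=\gamma w^q\re\,(K_lv_{\bar l}).
\]
The other terms add up to $v$ times
\[
\Big(T^{i\bar j}u_{il}u_{\bar j\bar l}+2\kappa\frac{\re a}w+\kappa^2\frac{|\partial u|^2\tau}{w^2}\Big)+Q,\qquad Q:=\sum_i\lambda_iL_i+2\kappa\frac\ell w+\kappa\frac{|\partial u|^2\tau}{w^2}.
\]
The expression in parentheses equals $(mw/v)^2T^{i\bar j}v_{il}v_{\bar j\bar l}$. In diagonal coordinates, the Cauchy--Schwarz inequality and Lemma \ref{lem:newton} give
\[
\ell^2=\Big(\sum_iL_i|u_i|^2\Big)^2\le\tau\sum_i\frac{L_i^2}{T_i}|u_i|^2\le\frac{|\partial u|^2\tau}\kappa\sum_i\lambda_iL_i.
\]
Hence $Q\ge0$. This proves \eqref{eq:id} for $\beta=0$.

For the second field, \eqref{eq:T} gives $T^{i\bar j}\theta_{i\bar j}=kF+z^lF_l$. The two terms containing first derivatives of $\theta$ cancel in the real part, and we get
\begin{align*}
\re\,\partial_{\bar j}Z^{\bar j}&=\re\Big[w(kF+z^lF_l)+kF\theta-\frac kn\big(nwF+wz^lF_l-F\theta\big)\Big]\\
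&=\frac1\kappa\re\big(wz^lF_l+pF\theta\big)=\frac1\kappa w^q\re\,(z^lK_l).
\end{align*}
Since $(|z|^2)_{\bar l}=z^l$, the identity follows.
\end{proof}

On a ball the flux of $W$ contains no second derivatives other than $F$.

\begin{lemma}\label{lem:flux}
Let $u\in C^\infty(\overline{B_R})$ be admissible and constant on $\partial B_R$. Put $g=R^{-2}z^lv_l$ on $\partial B_R$. Then $g\ge0$ and
\begin{multline}\label{eq:flux}
\int_{B_R}\frac{m^2w^2}{v}T^{i\bar j}v_{il}v_{\bar j\bar l}+\gamma\int_{B_R}w^q\re\big[K_l(v-\beta|z|^2)_{\bar l}\big]\\
\le\frac{\gamma R}2\int_{\partial B_R}w^q(g-\beta)\big[K-Dg^k(v-R^2g)\big]\,dS.
\end{multline}
\end{lemma}

\begin{proof}
We have $g=vf/(mw)$, and $f\ge0$ because $u$ is subharmonic. By unitary invariance it suffices to compute the flux at $(0,\dots,0,R)$, where its density is $\frac12\re W^{\bar n}$. At this point $u_i=Rf\delta_{in}$, $\theta=R^2f$ and $\theta_i=u_i+Ru_{in}$. Using \eqref{eq:b2} and $\kappa k/n=1/m$, we find
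\[
\re Y^{\bar n}=(1+\kappa^{-1})Rvf\,\Xi,\qquad\re Z^{\bar n}=\kappa^{-1}Rw\,\Xi,
\]
where
\[
\Xi=F-\binom nkf^k\Big(1-\frac{R^2f}{mw}\Big).
\]
Since $(w/v)^k=v^{-n}=vw^p$, we have $\Xi=w^p[K-Dg^k(v-R^2g)]$. Thus $\re W^{\bar n}=\gamma Rw(g-\beta)\Xi$, and it remains to integrate \eqref{eq:id}.
\end{proof}

In both applications we take $u=0$ on $\partial B_R$ and $c=U_1(R)$. Since $mq=n+1+m$, this gives
\begin{equation}\label{eq:small}
v=1+R^2\ \text{ on }\partial B_R,\qquad R^3\int_{\partial B_R}w^q\,dS\le CR^{-2m}.
\end{equation}

\begin{proof}[\textbf{Proof of the inequality \eqref{eq:main}}]
\emph{Step 1: reduction.} Let $F_0\in C^\infty(\C^n)$ satisfy $0<F_0\le CU_1^p$, and put $\phi_R=\PP_RF_0$. By comparison, $|\phi_R|\le CU_1$ and $\phi_R$ decreases as $R$ increases. Let $\phi$ be the limit. Then $E(\phi_R)$ increases to $E_0=\int|\phi|F_0\in(0,\infty)$. We claim that
\begin{equation}\label{eq:claim}
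S\|\phi\|_q^{k+1}\le E_0.
\end{equation}
Assume this. Since $E_0\le\|\phi\|_q\|F_0\|_{q'}$, we get $E_0^k\le S^{-1}\|F_0\|_{q'}^{k+1}$. For $u\in\D(\Omega)$, we let $R\to\infty$ and then $t\to0$ in \eqref{eq:holder}, and obtain
\[
\int_\Omega|u|F_0\le\big(E(u)/S\big)^{\frac1{k+1}}\|F_0\|_{q'}.
\]
We may take for $F_0$ any nonnegative test function plus $\varepsilon U_1^p$. So \eqref{eq:main} follows by duality.

\emph{Step 2: the truncated problem.} Fix $\Psi\in C^\infty(\mathbb R)$ with $\Psi=0$ on $(-\infty,1]$, $\Psi'>0$ on $(1,\infty)$ and $\Psi(+\infty)=1$. Fix $N>1$. The claim \eqref{eq:claim} is unaffected if $F_0$ is multiplied by a constant, so we may assume that
\[
|\phi|\le U_N,\qquad E_0<E(-U_2).
\]
Define $G(z,t)=\int_0^t\Psi(r^{-1/m}-|z|^2)\,r^p\,dr$. It is nondecreasing in $t$, and
\begin{equation}\label{eq:G}
G(z,t)\le\frac{t^q}q\quad(t\ge0),\qquad G(z,t)\ge\Psi(N)\frac{t^q}q\quad\big(0\le t\le U_N(z)\big).
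\end{equation}
Let $c=U_1(R)$ and $\eta=e^{-R}$. We apply Proposition \ref{prop:var} with $u_0=\phi_R$ and $H(z,t)=(\partial_tG)(z,c-t)+\eta$. This $H$ is bounded, because $\partial_tG(z,t)=0$ for $t\ge U_1(z)$. We obtain $u=u_R$ and $\mu=\mu_R$. With $w=c-u$, $v=w^{-1/m}$ and $h=v-|z|^2$, we have
\begin{gather}
K=\mu\big(\Psi(h)+\eta v^{n+1}\big),\qquad E(u)=E(\phi_R)\le E_0,\label{eq:K}\\
\int_{B_R}G(z,w)+\eta\int_{B_R}|u|\ge\frac{\Psi(N)}q\|\phi_R\|_q^q.\label{eq:lower}
\end{gather}
Moreover, \eqref{eq:young} with $\psi=U_s(R)-U_s$ gives, for every $s>0$,
\begin{equation}\label{eq:lsc}
(k+1)Ds\int_{B_R}|u|\,U_s^p\le E_0+kE(-U_s).
\end{equation}

\emph{Step 3: bounds for large $R$.} Let $s^*=\max h$, so that $w\ge U_{s^*}$ and $s^*\le1+R^2$. If $s^*\le2$, then $|u|\ge U_2-c$. For large $R$ this contradicts \eqref{eq:lsc} with $s=2$, because $E_0<E(-U_2)$. Hence $s^*>2$. Since $h=1$ on $\partial B_R$, the maximum of $h$ is attained at an interior point. There $u+U_{s^*}$ has a maximum and $w=U_{s^*}$, so $K\le Ds^*$ by \eqref{eq:bubble}. Thus
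\[
\mu\le D(1+R^2)/\Psi(2).
\]
In particular, $\mu\eta<DU_1^p$ in $B_R$ for large $R$.

It follows that
\begin{equation}\label{eq:upper}
w\le U_1\quad\text{in }B_R.
\end{equation}
Indeed, otherwise $w-U_1$ has a positive interior maximum. At that point $\Psi(h)=0$, so $\mu\eta=\sigma_k[u]\ge\sigma_k[-U_1]=DU_1^p$, a contradiction.

From \eqref{eq:upper} we get $E(\phi_R)=\mu\int|u|(\Psi(h)w^p+\eta)\le C\mu$. Hence $\mu$ is bounded below by a positive constant. By \eqref{eq:G}, \eqref{eq:lower} and \eqref{eq:upper}, there is $\rho_0$ such that $\int_{B_{\rho_0}}w$ is bounded below by a positive constant. Since $w$ is positive and superharmonic, the mean value inequality shows that for every $\rho$ and all large $R$,
\begin{equation}\label{eq:local}
w\ge c_\rho>0,\qquad1\le h\le C_\rho\qquad\text{in }B_\rho.
\end{equation}

\emph{Step 4: the identity.} We use \eqref{eq:flux} with $\beta=1$. By \eqref{eq:upper}, $h$ attains its minimum on all of $\partial B_R$, so $0\le g\le1$. Therefore
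\[
(g-1)\big[K-Dg^k(v-R^2g)\big]\le D(1+R^2),
\]
and by \eqref{eq:small} the right side of \eqref{eq:flux} is at most $CR^{-2m}$. On the left, \eqref{eq:K} gives
\[
\re\,(K_lh_{\bar l})=\mu\Psi'(h)|\partial h|^2+(n+1)\mu\eta v^n\re\big[v_l(v_{\bar l}-z^l)\big]\ge\mu\Psi'(h)|\partial h|^2-C\mu\eta v^n|z|^2.
\]
The last term is exponentially small in $R$. We conclude that
\[
\int_{B_R}w^q\,\Psi'(h)|\partial h|^2\to0\qquad\text{as }R\to\infty.
\]
Let $\Theta(t)=\int_1^t\sqrt{\Psi'}$. By \eqref{eq:local}, $\Theta(h)$ is locally bounded and its gradient tends to zero in $L^2_{\rm loc}$. So $\Theta(h)$ converges almost everywhere to a constant along a sequence $R\to\infty$. Since $\Theta$ is strictly increasing on $[1,\infty)$, there is $s\in[1,\infty)$ with $h\to s$. That is, $w\to U_s$ and $|u|\to U_s$ almost everywhere.

Now \eqref{eq:G}, \eqref{eq:lower}, \eqref{eq:upper} and dominated convergence give $\|U_s\|_q^q\ge\Psi(N)\|\phi\|_q^q$. Fatou's lemma in \eqref{eq:lsc} gives $E(-U_s)\le E_0$. Hence, by \eqref{eq:bubble},
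\[
E_0\ge S\|U_s\|_q^{k+1}\ge\Psi(N)^{\frac{k+1}q}S\|\phi\|_q^{k+1}.
\]
The quotient $E_0/\|\phi\|_q^{k+1}$ does not depend on $N$. Letting $N\to\infty$ proves \eqref{eq:claim}.
\end{proof}

The critical inequality yields a $C^0$ estimate which does not depend on the size of the ball.

\begin{lemma}\label{lem:sup}
Let $F\in C^\infty(\overline{B_R})$ be positive and $\phi=\PP_RF$. Then, with $C=C(n,k)$,
\[
\|\phi\|_q^k\le S^{-1}\|F\|_{q'},\qquad\|\phi\|_\infty\le C\|F\|_\infty^{1/p}\Big(\int_{B_R}F^{q'}\Big)^{1/n}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:main} and H\"older's inequality. Let $V(t)=|\{\phi<-t\}|$. Applying \eqref{eq:main} to $\phi+t$ on $\{\phi<-t\}$, we get $S\|(|\phi|-t)_+\|_q^k\le\|F\|_\infty V(t)^{1/q'}$. Hence
\[
V(t+r)\le C\|F\|_\infty^{q/k}\,r^{-q}\,V(t)^{p/k}\qquad(r>0).
\]
Since $p/k=1+q/n$, Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KS80} gives
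\[
\|\phi\|_\infty\le t+C\|F\|_\infty^{1/k}V(t)^{1/n}.
\]
Take $t=\|\phi\|_\infty/2$ and use $V(t)\le t^{-q}\|\phi\|_q^q$ together with the first bound.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:cap}}]
We may assume that $A$ is compact and $|A|>0$. Take $B_R\supset\Omega$ and a smooth $F$ with $0<F\le1$, $F=1$ on $A$ and $\int_{B_R}F^{q'}\le2|A|$. Then $\phi=\PP_RF$ satisfies $\|\phi\|_\infty\le C|A|^{1/n}$. Testing the capacity with $\phi/\|\phi\|_\infty$ gives $\operatorname{Cap}_k(A,\Omega)\ge c|A|^{1-k/n}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:class}}]
Let $u$ solve \eqref{eq:EL} and put $w=-u$. Then $\int w^q=E(u)<\infty$.

\emph{Step 1: sharp decay.} Put $M(\rho)=\sup_{|z|\ge\rho}w$ and $\varepsilon(\rho)=\int_{|z|>\rho}w^q$. For $R>2\rho$, choose $F\in C^\infty(\overline{B_R})$ with
\[
0<F\le2M(\rho)^p,\qquad F\ge w^p\ \text{ in }B_R\setminus B_\rho,\qquad\int_{B_R}F^{q'}\le2\varepsilon(\rho).
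\]
Away from the origin, $-|z|^{-2m}$ is $k$-subharmonic and $\sigma_k[-|z|^{-2m}]=0$. By comparison in the annulus,
\[
w\le|\PP_RF|+M(\rho)(\rho/|z|)^{2m}+M(R)\qquad\text{in }B_R\setminus B_\rho.
\]
Using Lemma \ref{lem:sup} and letting $R\to\infty$, we get
\[
M(2\rho)\le\big(2^{-2m}+C\varepsilon(\rho)^{1/n}\big)M(\rho).
\]
Since $\varepsilon(\rho)\to0$, this gives $M(\rho)\le C_\delta\rho^{-2m+\delta}$ for every $\delta>0$. Then $\varepsilon(\rho)$ decays like a power of $\rho$, so $\sum_j\varepsilon(2^j)^{1/n}<\infty$. The same recursion now gives $M(\rho)\le C\rho^{-2m}$. Comparison in $B_R\setminus B_1$ also gives $w\ge c(|z|^{-2m}-R^{-2m})$ with $c=\min_{\partial B_1}w$. Therefore
\[
cU_1\le w\le CU_1\qquad\text{in }\C^n.
\]

\emph{Step 2: approximation.} Let $\hat w_R$ be a mollification of $w$, at a scale less than $1$, with $|\hat w_R/w-1|\le1/R$ on $\overline{B_R}$. Put
\[
u_R=\PP_R(\hat w_R^p),\qquad w_R=U_1(R)-u_R,\qquad v_R=w_R^{-1/m},\qquad K=(\hat w_R/w_R)^p.
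\]
By comparison,
\[
(1+1/R)^{p/k}u\le u_R\le(1-1/R)^{p/k}\big(u+M(R)\big).
\]
Hence $w_R\to w$ locally uniformly. Comparison with multiples of $U_1(R)-U_1$ gives $cU_1\le w_R\le CU_1$ and $K\le C$ in $B_R$, and $0\le g\le C$ on $\partial B_R$. By \eqref{eq:small}, the right side of \eqref{eq:flux} with $\beta=0$ is $O(R^{-2m})$.

We show that the term containing $K_l$ also tends to zero. Put $d_R=\log\hat w_R-\log w_R$. Then
\begin{equation}\label{eq:err}
\Big|\int_{B_R}w_R^q\,K_l\,(v_R)_{\bar l}\Big|\le C\int_{B_R}(1+|z|^2)^{-n-m}\,|\nabla d_R|\,|\nabla\log w_R|.
\end{equation}
A smooth positive superharmonic function $\omega$ satisfies $-\Delta\log\omega\ge|\nabla\log\omega|^2$. We multiply this by $\chi^2=(1+|z|^2)^{-n}$ and integrate by parts. For $\omega=w_R$ we integrate over $B_R$, using $|\nabla\log w_R|\le C/R$ on $\partial B_R$. For $\omega=\hat w_R$ we integrate over $\C^n$ with a cut-off. Since $\nabla\chi\in L^2(\C^n)$, we obtain
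\[
\int_{B_R}(1+|z|^2)^{-n}\big(|\nabla\log w_R|^2+|\nabla\log\hat w_R|^2\big)\le C.
\]
So the region $|z|>\rho$ contributes at most $C\rho^{-2m}$ to \eqref{eq:err}.

The functions $\log w_R$ and $\log\hat w_R$ are superharmonic and locally uniformly bounded. Hence $\Delta d_R$ is bounded in $L^1_{\rm loc}$. Also $d_R\to0$ locally uniformly. For every test function $\zeta\ge0$ we get
\[
\int\zeta|\nabla d_R|^2=-\int\zeta d_R\Delta d_R+\frac12\int d_R^2\Delta\zeta\to0.
\]
Thus \eqref{eq:err} tends to zero, and so does the first integral in \eqref{eq:flux}.

\emph{Step 3: conclusion.} On a fixed ball $B_\rho$, Proposition \ref{prop:alg} gives $T\ge c_\rho I/\sigma_1[u_R]$. The integral of $\sigma_1[u_R]$ over $B_\rho$ is bounded, because $u_R$ is subharmonic and uniformly bounded. Hence, for all $i,l$,
\[
\Big(\int_{B_\rho}|(v_R)_{il}|\Big)^2\le\int_{B_\rho}\sigma_1[u_R]\int_{B_\rho}\frac{|(v_R)_{il}|^2}{\sigma_1[u_R]}\to0.
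\]
So $v=w^{-1/m}$ satisfies $v_{il}=v_{\bar i\bar l}=0$ in the sense of distributions. All its third derivatives vanish, and $v$ is comparable to $1+|z|^2$. After a translation and a unitary change of variables,
\[
v=s+\sum_ib_i|z^i|^2,\qquad s>0,\quad b_i>0.
\]
Now $u_{i\bar j}=mv^{-m-1}\big(v_{i\bar j}-\frac nkv_iv_{\bar j}/v\big)$, so the equation becomes
\[
m^k\Big(\sigma_k(b)\,v-\frac nk\sum_i\sigma_{k-1}(b|i)\,b_i^2|z^i|^2\Big)=1.
\]
Here $(b|i)$ means that $b_i$ is omitted. It follows that $b_i\sigma_{k-1}(b|i)=\frac kn\sigma_k(b)$ for every $i$. Subtracting two of these relations gives $(b_i-b_j)\sigma_{k-1}(b|ij)=0$. Since $k<n$, we have $\sigma_{k-1}(b|ij)>0$. So all $b_i$ are equal to one number $b$, and $Dsb^k=1$.
\end{proof}

\begin{proof}[\textbf{Proof of the equality case in Theorem \ref{thm:main}}]
The functions \eqref{eq:family} give equality by \eqref{eq:bubble}. Conversely, let $u\in\D(\C^n)$ satisfy $E(u)=S\|u\|_q^{k+1}<\infty$, and put $F=|u|^p\in L^{q'}\cap L^\infty$. For $j\ge2$ choose $F_j\in C^\infty(\overline{B_j})$ with
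\[
\Big(1-\frac1j\Big)F\le F_j\le\Big(1-\frac1{j+1}\Big)F.
\]
The functions $\phi_j=\PP_jF_j$ decrease. By Lemma \ref{lem:sup}, their limit $\phi$ is a bounded subharmonic function in $L^q$. We have $E(\phi_j)\to E_0:=\int|\phi|F$, and \eqref{eq:main} gives $S\|\phi\|_q^{k+1}\le E_0$. From \eqref{eq:holder},
\[
\|u\|_q^q\le E(u)^{\frac1{k+1}}E_0^{\frac k{k+1}},\qquad\text{that is,}\qquad\|F\|_{q'}=\|u\|_q^p\le S^{\frac1{k+1}}E_0^{\frac k{k+1}}.
\]
Therefore $\|\phi\|_q\|F\|_{q'}\le E_0=\int|\phi|F$. This is the case of equality in H\"older's inequality, so $\phi=tu$ almost everywhere for some $t>0$. Both functions are subharmonic, so they agree everywhere. By Dini's theorem $\phi_j\to tu$ locally uniformly, and Proposition \ref{prop:weak} gives $t^k\sigma_k[u]=|u|^p$. Since $p\ne k$, a positive multiple of $u$ solves \eqref{eq:EL}. By Theorem \ref{thm:class}, $u$ has the form \eqref{eq:family}.
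\end{proof}

\end{document}
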